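\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheoremstyle{paper}{6pt}{6pt}{\normalfont}{}{\bfseries}{.}{.5em}{}
\theoremstyle{paper}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sub}{sub}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title{Sharp singularity asymptotics for random symmetric sign matrices}
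\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $S_n$ be a uniformly random symmetric $n\times n$ matrix with
entries in $\{-1,1\}$. We prove that, for every $\eps>0$,
\[
 \Prob[\det(S_n)=0]=n(n-1)2^{-n}+O_\eps\bigl(n^{3/2+\eps}2^{-n}\bigr).
\]
The main term comes from pairs of equal or opposite rows. This
confirms the conjecture that such pairs account for almost all
singular symmetric sign matrices. The best previous estimate was
$(1/2+o(1))^n$. The proof exchanges two vectors in an integral
lattice attached to a singular matrix. It also uses new estimates,
with exponentially small errors, for cokernels of random symmetric
matrices modulo exponentially large integers.
\end{abstract}
\maketitle

\section{Introduction}

A sign matrix is singular whenever two of its rows are equal or
opposite. Our main result shows that, for a random symmetric matrix,
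all other causes of singularity are together less likely by a power
of the dimension.

\begin{theorem}\label{thm:main}
Fix $\eps>0$. Let $S_n$ be a symmetric $n\times n$ matrix whose
entries on and above the diagonal are independent uniform signs. Then
\[
 \Prob[\det(S_n)=0\text{ and no two rows are equal or opposite}]
 \le C_\eps n^{3/2+\eps}2^{-n}.
\]
Consequently,
\[
 \Prob[\det(S_n)=0]=\bigl(1+O_\eps(n^{-1/2+\eps})\bigr)n^22^{-n}.
\]
\end{theorem}

The order $n^22^{-n}$ is the subject of a well-known conjecture; see
Campos, Mattos, Morris, and Morrison~\cite{CMMM}. The closest earlier
result is the estimate $2^{-n+o(n)}$ obtained by OpenAI
in~\cite{OAI}. The analogue of Theorem~\ref{thm:main} for matrices
with all $n^2$ entries independent was proved by Hu, Song, and Wu
in~\cite[Corollary~1.2]{HSW}.

We call a symmetric matrix with entries in $\{0,1\}$ \emph{binary}.
It is \emph{trivially singular} if it has a zero row or two equal rows.

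\begin{corollary}\label{cor:binary}
A uniformly random binary $n\times n$ matrix $A$ is singular with
probability $\binom{n+1}2 2^{-n}+O_\eps(n^{3/2+\eps}2^{-n})$.
\end{corollary}

\begin{proof}
Multiply $S_{n+1}$ by a sign and conjugate it by a diagonal sign
matrix, so that its first row consists of ones. The Schur complement
of its first entry is then $-2A$, with $A$ uniform. Under this
correspondence, $S_{n+1}$ has two equal or opposite rows exactly when
$A$ is trivially singular.
\end{proof}

We use this correspondence in the other direction, and work with
binary matrices throughout.

\begin{remark*}
Our proof uses three results from the preprint~\cite{OAI}, stated in
Lemma~\ref{lem:oai}. It is therefore not an independent proof of the
exponential rate. We do not expect the error term in
Theorem~\ref{thm:main} to be optimal.
\end{remark*}

\subsection{Background}

For matrices with independent signs, Kahn, Koml\'os, and
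Szemer\'edi proved the first exponential singularity bound
in~\cite{KKS}. The rate $1/2$ was determined by Tikhomirov
in~\cite{Tik}, and the asymptotic formula by Hu, Song, and Wu
in~\cite{HSW}. These arguments rely on the independence of the rows.

For symmetric matrices, Costello, Tao, and Vu showed in~\cite{CTV}
that the singularity probability is $o(1)$. After a series of
improvements, an exponential bound was reached by Campos, Jenssen,
Michelen, and Sahasrabudhe in~\cite{CJMS}. Liang, Yu, and Yu gave a
short proof in~\cite{LYY}, which covers all coranks and assumes only a
bound on the atoms of the entries. The exponential rates for uniform
and biased signs were determined in~\cite{OAI,OAIb}.

The moments of the cokernel of a random symmetric matrix were computed
by Wood in~\cite{Wood}. Quantitative and global universality results
were obtained by Nguyen and Wood in~\cite{NW} and by Shen
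in~\cite{Shen}. Here we need such estimates for groups of exponential
size, and we prove them in Section~\ref{sec:coker}.

\subsection{Proof ideas}

Let $B$ be an invertible binary matrix of size $n-1$. We have to show
that, on average, it has at most $n^{3/2+o(1)}$ nontrivial singular
extensions.

Our main step is an exchange. A singular extension of $B$ is the Gram
matrix of $n$ vectors in an integral lattice of rank $n-1$. Suppose
that $N$ extensions live in one lattice. Keep $n-3$ of the vectors,
and project the lattice to the plane orthogonal to them. For a prime
$q$ slightly smaller than $N$, a proportion at least about $1/q$ of
the pairs of new vectors are proportional modulo $q$ in this plane.
Such a pair and the $n-3$ kept vectors have a Gram matrix $B'$ with
$q^2\mid\det(B')$. But $B'$ is binary except in one entry, and only a
proportion about $q^{-2}$ of such matrices have this divisibility
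property. Hence $N$ extensions occur with probability at most about
$R/N$, where $R$ counts the values of the exceptional entry. We obtain
$R=n^{1/2+o(1)}$, and there are $O(n)$ dyadic values of $N$.

To make this rigorous we must count the lattices containing $B'$, and
rule out pairs that are exactly proportional. For this we control the
cokernel modulo all integers. The block comparison of~\cite{LYY}
reduces the problem to independent entries. We then combine the
swapping method of~\cite{KKS,TV,HKSS} with an entropy inequality for
sums of dilates.

These estimates fail with probability $e^{-cn}$, which is much larger
than $2^{-n}$. To discard such failures, we bound the $4/3$-moment of
the number of extensions. This step follows the discriminant group
method of~\cite{OAI}. The gain over the first moment comes from
deleting an arithmetically generic index.

\subsection{Notation}

Random binary matrices are uniform, and $n$ is large. Positive
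constants $c,C$ may depend on parameters already fixed. An event is
\emph{typical} if it has probability at least $1-e^{-cn}$. We write
$A^{(I)}$ for $A$ with the rows and columns in $I$ deleted, and
$\sigma_1\le\sigma_2\le\cdots$ for singular values. Let $\T=\R/\Z$,
and let $\tau(s)$ be the number of divisors of $s$.

A finite abelian group $G$ has invariant factors $s_1,s_2,\ldots$,
with $s_{j+1}\mid s_j$. Its \emph{layer} at a prime power $p^e$ has
\emph{height} $r=r_{p,e}=\#\{j:p^e\mid s_j\}$. Products involving $p$
and $r$ run over layers. Let $G[a]=\{x:ax=0\}$, let $\sub(G)$ be the
number of subgroups, and put
\[
 \tau(G)=\prod_j\tau(s_j),\qquad \nu(G)=\prod_{r\ge2}p^{r^2}.
\]

For a symmetric integer matrix $B$, let $G_B=\Z^n/B\Z^n$. Its
characters are the vectors $w\in\T^n$ with $Bw=0$. If $B$ is
invertible, we write $s_j(B)$ for the invariant factors of $G_B$, and
equip $G_B$ with the nondegenerate pairing
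$b(x,y)=x^TB^{-1}y\in\Q/\Z$. A subgroup is \emph{isotropic} if $b$
vanishes on it. Let $T(B)$ be the number of maximal isotropic
subgroups. This is also the number of maximal integral lattices in
$\Q^n$ that contain $\Z^n$, for the bilinear form $B$.

\subsection{Organization}

Section~\ref{sec:prelim} states the results that we quote and counts
isotropic subgroups. Section~\ref{sec:red} reduces the problem to
delocalized kernels. Section~\ref{sec:coker} proves the cokernel
bounds, and Section~\ref{sec:ext} bounds the number of singular
extensions. Section~\ref{sec:exchange} carries out the exchange and
finishes the proof.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic tools}

In this subsection, $B$ is a random binary $n\times n$ matrix.

\begin{lemma}[Rank bounds]\label{lem:rank}
Let $X$ be a fixed symmetric matrix.
\begin{enumerate}
\item[(a)] Over $\R$, we have $\Prob[\det(B+X)=0]\le2e^{-cn}$.
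\item[(b)] The indices of two independent columns of a real symmetric
matrix belong to an invertible principal submatrix of size at most four.
\item[(c)] Over any field, $\Prob[\corank(B+X)\ge k]\le2^{n-k^2/2}$.
\end{enumerate}
\end{lemma}

Parts (a) and (b) are cases of~\cite[Theorem~1.1 and Lemma~2.3]{LYY}.
For (c), choose a largest invertible principal submatrix. The vanishing
of its Schur complement determines at least $k^2/2$ bits.

\begin{lemma}[Small singular values]\label{lem:spec}
Fix $0<\kappa<1/2$.
\begin{enumerate}
\item[(a)] There is an absolute $c_0>0$ such that, for $j\le c_0n$ and
$t\ge0$,
\[
 \Prob[\sigma_j(B)\le tn^{-1/2}]
 \le Cn\bigl((Ct)^{\max\{1,j-1\}}+e^{-cn}\bigr).
\]
\item[(b)] With probability $1-O(n^{-200})$, we have
$\sigma_{20}(B)\le n^{-1/2+\kappa}$, and at most $n^{1-\kappa/2}$
singular values are below $n^{1/2-\kappa}$.
\item[(c)] With probability $1-O(e^{-n^{3/2}})$, only $o(n)$ singular
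values are below $n^{1/4}$.
\end{enumerate}
\end{lemma}

For sign matrices, (a) follows from~\cite[Theorems~1.1 and~1.3]{CJMSL},
(b) from the local semicircle law~\cite{EYY}, and (c) from the
semicircle law and the concentration inequality of~\cite{GZ}. Part (a)
transfers to $B$ because, in the proof of Corollary~\ref{cor:binary},
the inverse of the Schur complement is a submatrix of the inverse.
Parts (b) and (c) transfer by interlacing, since $2B$ is a rank one
perturbation of a sign matrix.

The next lemma collects what we use from~\cite{OAI}. Part (a) combines
the lemmas on robust cube extraction and robust image lattices in
Section~3 of that paper, which rest on the reverse Minkowski
theorem~\cite{RSD}. Part (b) is its low-height cover theorem in
Section~4. Part (c) follows from its potential moment proposition in
Section~2, where each layer of height at least two has coefficient at
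least $7/5$.

\begin{lemma}[Lattice and moment estimates]\label{lem:oai}
Let $\ell=\log\log n$.
\begin{enumerate}
\item[(a)] Every nonempty $S\subseteq\{0,1\}^n$ has a subset $S_0$ of
affine dimension at least $\log_2|S|-n/\ell$ with the following
property. If $\Psi$ is an injective rational linear map and
$\|\Psi x\|_2\le2\sqrt n$ on $S_0$, then the lattice generated by
$\Psi(S_0-S_0)$ has covolume at most $e^{Cn\ell}$ in its span.
\item[(b)] There is a list of at most $2^{n^2/\ell^3}$ rational
subspaces of $\R^n$ with the following property. If $U$ is rational
and $U\cap\Z^n$ has covolume at most $e^{n\ell^2}$, then some $U'$ in
the list has $\dim(U+U')-\dim(U\cap U')\le n/\ell^3$.
\item[(c)] We have
$\E\bigl[\mathbf1_{\{\det(B)\ne0\}}2^{(7/5)\log_{n+1}s_2(B)}\bigr]
\le2^{o(n)}$.
\end{enumerate}
\end{lemma}

\subsection{Finite abelian groups}

We have $|\End G|=\prod p^{r^2}$ and
$|{\wedge^2}G|=\prod p^{r(r-1)/2}$. Moreover,
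\begin{equation}\label{eq:groups}
 |\Aut G|\ge\frac{|\End G|}{\tau(G)},\qquad
 \sub(G)\le\min\bigl\{|\End G|,\ \tau(G)^2\nu(G)^{1/4}\bigr\}.
\end{equation}
Indeed, $|\Aut G|/|\End G|$ has one factor $1-p^{-i}\ge1/2$ for each
primary cyclic summand, and every subgroup is the image of an
endomorphism. By Birkhoff's formula~\cite{Butler}, a $p$-group has at
most $2^{k_1}\prod_ep^{k_e(r_e-k_e)}$ subgroups with heights $(k_e)$.
There are at most $\tau(G)$ isomorphism types of subgroups, which gives
the last bound.

Let $\mathcal G$ be the set of isomorphism classes of groups with
$s_1=s_2$, that is, with no layer of height one. Then
\begin{equation}\label{eq:sum}
 \sum_{G\in\mathcal G}\tau(G)^4\prod p^{-\max\{3/2,\,r^2/5\}}<\infty.
\end{equation}
To see this, note that a $p$-group with $m_r$ layers of height $r$ has
$\tau(G)\le\prod_r(m_r+1)^r$. Summing over the $m_r$ gives an Euler
factor $1+O(p^{-3/2})$.

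\begin{lemma}[Isotropic subgroups]\label{lem:iso}
Let $B$ be an invertible symmetric integer matrix, and let
$s_j=s_j(B)$. There are at most $10\tau(s_2)$ subgroups $P\le G_B$ on
which $s_3b$ vanishes, such that every isotropic subgroup lies in one
of them. Also,
\begin{equation}\label{eq:T}
 T(B)\le10\tau(s_2)\sub(G_B/s_3G_B).
\end{equation}
\end{lemma}

\begin{proof}
The pairing $s_3b$ is nondegenerate on $G_B/G_B[s_3]$, which has two
generators. Let $P$ range over the preimages of its maximal isotropic
subgroups. We count these at each prime $p$.

A cyclic $p$-part has only one. Otherwise, let the exponents of the
$p$-part be $a\ge a'\ge1$, and lift the Gram matrix of two generators
to a rational symmetric matrix $\Omega$. Isotropic subgroups
correspond to lattices in $\Q_p^2$ that are integral for $\Omega$ and
contain $L_0=\Omega^{-1}\Z_p^2$. On $L_0$, the quadratic form
$x^T\Omega x$ takes a value of valuation at most $a'+v_p(2)$.

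Consider the lattices $L$ that are maximal among those on which this
form takes values in $\Z_p$. If the form is anisotropic, it is a
multiple of a field norm, and $L$ is unique. Otherwise it equals
$x_1x_2$ in suitable coordinates. Every lattice has a vector
minimizing both $v_p(x_1)$ and $v_p(x_2)$. Hence the lattices $L$ are
$p^k\Z_p\oplus p^{-k}\Z_p$, and at most $a'+1+v_p(2)$ of them contain
$L_0$. For odd $p$, these are the maximal integral lattices. For $p=2$,
a maximal integral lattice lies between $2L$ and $L$ for some $L$,
which leaves five choices. This proves the first claim.

If a maximal isotropic subgroup $H$ lies in $P$, then $H+s_3P$ is
isotropic. Thus $s_3P\le H\le P$. Since $P/s_3P$ is isomorphic to a
subgroup of $G_B/s_3G_B$, we obtain~\eqref{eq:T}.
\end{proof}

\section{Reduction to delocalized kernels}\label{sec:red}

Let $\delta_0>0$ be a small absolute constant. We call a binary matrix
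$A$ \emph{delocalized} if
\begin{equation}\label{eq:deloc}
 \|u_I\|_2\ge\delta_0\|u\|_2
\end{equation}
whenever $|I|\ge10^{-12}n$ and $Au$ has at most two nonzero
coordinates. This is a form of the no-gaps property of Rudelson and
Vershynin~\cite{RVg}. We need a failure probability below $2^{-n}$.

\begin{proposition}[Delocalization]\label{prop:deloc}
The probability that a random binary $n\times n$ matrix is singular,
but neither trivially singular nor delocalized, is at most
$2^{-n}e^{-cn}$.
\end{proposition}

\begin{proof}
Write $2A=\mathbf1\mathbf1^T+S$. For a suitable constant $K$, we have
$\|S\|\le K\sqrt n$ except with probability $4^{-n}$. Let $u$ be a unit
vector violating~\eqref{eq:deloc}. Then $Su$ is constant outside two
coordinates. At the cost of a factor $n^{O(1)}$, fix these coordinates
and a number $t$ within $1/n$ of the constant. Omitting the two
coordinates, we have, for every $u'$,
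\begin{equation}\label{eq:net}
 \|Su'-t\mathbf1\|_2\le K\sqrt n\|u-u'\|_2+1.
\end{equation}
Choose constants $1\gg\eta_1\gg\eta_2\gg\eta_3\gg\delta_0$.

Suppose first that $u$ is within $\eta_1$ of a multiple of some
$u_0\in\{e_i,e_i\pm e_j\}$. Then the integer vector $Su_0$ is constant
outside $O(\eta_1^2n)$ coordinates. This event depends on two columns
and has probability at most $2^{-n}e^{\eta_1n}$. The two columns of $A$
are independent, since $A$ is not trivially singular. Choose a
principal block as in Lemma~\ref{lem:rank}(b), and condition on its
columns. By Lemma~\ref{lem:rank}(a), its Schur complement is singular
with probability $O(e^{-cn})$. This suffices for small $\eta_1$.

Suppose next that the first case fails, but $u$ is within $\eta_3$ of a
vector with at most $\eta_3n$ nonzero coordinates. Choose such a sparse
vector $u'$, with $\|u-u'\|_2\le2\eta_3$, from a net of size
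$e^{\eta_2n}$. We claim that a random signed sum of its coordinates
lies in a given interval of radius $\eta_2$ with probability at most
$3/8$. If three coordinates exceed $\eta_2$ in absolute value, this is
the Erd\H{o}s--Littlewood--Offord bound. If not, and the coordinates
after the two largest have norm at least $C\eta_2$, it follows from the
Berry--Esseen theorem. In the remaining case, the four signed sums of
the two largest coordinates are more than $2\eta_2$ apart, because the
first case fails. By~\eqref{eq:net}, all but $\eta_2n$ coordinates of
$Su'$ are within $\eta_2$ of $t$. The coordinates outside the support of
$u'$ are independent, so this case has probability at most $(2/5)^n$.

Otherwise $u$ is incompressible. Put $\zeta=10^{-12}$, and fix $I$ at
the cost of a factor $2^n$. Choose $u'$ supported outside $I$, with
$\|u-u'\|_2\le2\delta_0$, from a net of size
$(3/\delta_0)^{(1-\zeta)n}$. By~\cite[Lemma~3.4]{RV}, there is a set
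$J$ with $cn\le|J|\le\zeta n/2$ on which $|u'_j|\asymp n^{-1/2}$.
Condition on all entries outside the block $J^c\times J$ and its
transpose. The coordinates of $Su'$ in $J^c$ are then independent. By
the Berry--Esseen theorem and tensorization~\cite[Lemma~2.2]{RV},
\eqref{eq:net} has probability at most $(C\delta_0)^{n-|J|-2}$, with
$C$ independent of $\delta_0$. The total is at most
$C^n\delta_0^{\zeta n/2-2}\le4^{-n}$.
\end{proof}

\section{Cokernel bounds}\label{sec:coker}

Let $\mu_\beta$ be the law on $\Z$ with characteristic function
$t\mapsto\exp(-\beta\sin^2\pi t)$ on $\T$. It is the law of a
continuous-time simple random walk. For $\xi\in\T^m$, let
$|\xi|=(\sum_i\sin^2\pi\xi_i)^{1/2}$; this satisfies the triangle
inequality. For a finite subgroup $\Gamma\le\T^m$, put
\[
 W_\beta(\Gamma)=\sum_{\xi\in\Gamma}e^{-\beta|\xi|^2},\qquad
 \rho_\beta(\Gamma)=\frac{W_\beta(\Gamma)}{|\Gamma|},\qquad
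 d_\beta(\Gamma)=\log\frac{W_{\beta/2}(\Gamma)}{W_\beta(\Gamma)}.
\]
Then $\rho_\beta(\Gamma)$ is the mass of the annihilator
$\Gamma^\perp\le\Z^m$ under $\mu_\beta^{\otimes m}$. Since
$|\cos\pi t|\le\exp(-\frac12\sin^2\pi t)$, a uniform vector in
$\{0,1\}^m$ lies in any given coset of $\Gamma^\perp$ with probability
at most $\rho_{1/2}(\Gamma)$. For a torsion vector $w$, write
$\rho(w)=\rho_{1/2}(\langle w\rangle)$. We also use Odlyzko's bound: a
subspace of $\F_p^m$ of codimension $u$ has mass at most
$e^{-c_\beta u}$ under $\mu_\beta^{\otimes m}$.

\subsection{An entropy inequality}

The following lemma uses an entropy form of Bukh's bound for sums of
dilates~\cite{Bukh}; see also~\cite{GGMT}.

\begin{lemma}[Dilation]\label{lem:dilate}
Let $\beta\in\{1/4,1/2\}$ and $d=d_\beta(\Gamma)$.
\begin{enumerate}
\item[(a)] For every integer $a\ge2$, we have
$W_\beta(\Gamma)\le a^{Cd}W_\beta(a\Gamma)$.
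\item[(b)] If $\Gamma^\perp$ contains $m$ linearly independent vectors
with entries in $\{0,1,2\}$, then $W_\beta(\Gamma)\le(3m)^{Cd}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi,\xi'$ be independent elements of $\Gamma$ with law
proportional to $e^{-\beta|\xi|^2}$. Jensen's inequality gives
\begin{equation}\label{eq:energy}
 \E|\xi|^2\le8d.
\end{equation}
Every random $\zeta\in\Gamma$ has entropy
$H(\zeta)\le\log W_\beta+\beta\E|\zeta|^2$, with equality for $\xi$.
Hence $H(\xi)\ge\log W_\beta$ and $H(\xi-\xi')\le H(\xi)+Cd$.

Let $X,X'$ be the lifts of $\xi,\xi'$ to $(-1/2,1/2]^m$. Given
$\xi-\xi'$, each coordinate of $X-X'$ has at most two possible values.
At most $2|\xi-\xi'|^2$ coordinates of $\xi-\xi'$ are at distance at
least $1/4$ from zero, and these contribute $O(d)$ to the conditional
entropy. At any other coordinate, $X_i-X_i'$ takes the value nearer to
zero unless $|X_i|,|X_i'|>1/4$. This has probability $p_i^2$, where
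$p_i=\Prob[|X_i|>1/4]$, and so contributes $O(p_i)$. Since
$\sum p_i\le2\E|\xi|^2$, we obtain $H(X-X')\le H(X)+Cd$.

Put $\Delta(a)=H(X-aX')-H(X)$. Dilation preserves entropy in $\R^m$,
so the Ruzsa triangle inequality~\cite{Tao} gives
$\Delta(aa')\le\Delta(a)+\Delta(a')$. Let $X''$ be a third copy, and
put $U=X-aX'-X''$. Each of $(X,X')$ and $(U,X''-X')$ determines
$X-(a+1)X'$, and together they determine $(X,X',X'')$. By
submodularity,
\[
 H(X-(a+1)X')\le H(U)+\Delta(1)\le H(X-aX')+2\Delta(1).
\]
The second step uses $H(X+Y+Z)+H(X)\le H(X+Y)+H(X+Z)$ for independent
variables. The binary expansion of $a$ now gives
$\Delta(a)\le Cd\log a$ for $a\ge2$.

Let $L$ be the preimage of $\Gamma$ in $\R^m$. Since $X-aX'$
determines $X$ modulo $aL$, we have
$H(X\bmod aL)\le\Delta(a)$. Thus some coset of $a\Gamma$ has
probability at least $a^{-Cd}$. The zero coset is the most likely one,
because $e^{-\beta|\xi|^2}$ is a characteristic function. This proves
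(a).

For (b), take $a=3m$. A vector of $L$ with entries at most $1/a$ in
absolute value is orthogonal to the given basis, and so vanishes.
Hence $X\bmod aL$ determines $X$, and $\log W_\beta\le\Delta(a)$.
\end{proof}

\begin{lemma}[Short characters]\label{lem:short}
There are absolute constants $0<\gamma\le1/8$ and $t_0>0$ such that
$d^*=\log(W_\gamma/W_{1/4})$ has the following properties for large $m$.
\begin{enumerate}
\item[(a)] If $d^*(\Gamma)\le t_0$, then $W_{1/4}(\Gamma)\le1.1$.
\item[(b)] If some $\eta\in\Gamma$ has $|\eta|\le1$ and at least
$m^{1/3}$ nonzero coordinates, then $d^*(\Gamma)\ge100$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use~\eqref{eq:energy} with $\beta=1/4$ and $d\le d^*$. The norms of
successive multiples of an element $\eta$ differ by at most $|\eta|$,
and their mean square is half the size of its support.

In (a), the ball $|\xi|\le0.1$ has probability at least $1-800t_0$. If
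it contained a nonzero element, some multiple of that element would
have norm in $[0.5,0.6]$. Translating the ball by this multiple would
give a disjoint set with at least $e^{-1}$ times its probability. For
small $t_0$ this is impossible, so $1/W_{1/4}\ge1-800t_0$.

In (b), suppose that $d^*<100$. The ball $|\xi|\le40$ then has at
least $W_{1/4}/2$ elements. Let $J=\lceil e^{102}\rceil$, and translate
the ball by multiples of $\eta$ with norms within $1$ of
$100,200,\ldots,100J$. The translates are disjoint. For
$\gamma=(200J)^{-2}$, we get $W_\gamma\ge JW_{1/4}/(2e)$, a
contradiction.
\end{proof}

\subsection{Independent entries}

For $F\in G^m$, let $\Gamma_F=\{(\chi(F_i))_{i\le m}:\chi\in\widehat G\}$.
Its order is that of the subgroup generated by the $F_i$. Call $F$
\emph{structured} if $\Gamma_F$ has a nonzero element with
$|\xi|^2\le m/10$. Let $Z$ be an $m\times m$ matrix with independent
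entries of law $\mu_{1/4}$, so that
$\Prob[ZF=0]=\rho_{1/4}(\Gamma_F)^m$.

\begin{lemma}[Kernel sums]\label{lem:iid}
Suppose that $|\End G|\le e^{\delta m}$, where $\delta>0$ is a small
absolute constant. Then, for all $t\ge t_0$,
\begin{align}
 \sum_{d^*(\Gamma_F)\ge t}\Prob[ZF=0]&\le e^{-tm/4},\label{eq:i1}\\
 \sum_{F\text{ structured}}\Prob[ZF=0]&\le e^{-cm},\label{eq:i2}\\
 \sum_F\Prob[ZF=0]&\le\sum_F|\Gamma_F|^{-m}+e^{-cm}
 \le\sub(G)+1.\label{eq:i3}
\end{align}
\end{lemma}

\begin{proof}
Fix $F$, and put $\Gamma=\Gamma_F$ and $d=d_{1/4}(\Gamma)$. We first
prove a conditional form of Odlyzko's bound, in the spirit of the
negative correlation estimates of~\cite{CJMS}. Let
$\Gamma_1\le\T^m$ be isomorphic to $(\Z/a)^u$, let
$\Gamma'=\Gamma+\Gamma_1$, and put
$\eta=\rho_{1/4}(\Gamma')/\rho_{1/4}(\Gamma)$. Then
$a\Gamma'\le\Gamma$ and $d_{1/4}(\Gamma')\le d+\log(1/\eta)$.
Lemma~\ref{lem:dilate}(a) gives
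\[
 \frac{\eta a^u}{|G[a]|}\le\frac{W_{1/4}(\Gamma')}{W_{1/4}(\Gamma)}
 \le a^{C(d+\log(1/\eta))}.
\]
Hence, for $Y$ with law $\mu_{1/4}^{\otimes m}$,
\begin{equation}\label{eq:odl}
 \Prob[Y\in\Gamma_1^\perp\mid Y\in\Gamma^\perp]=\eta
 \le\exp\bigl(-c(u-Cd-\log_a|G[a]|)\bigr).
\end{equation}

Let $Z'$ be obtained from $Z$ by giving the entries in the first
$\lfloor m/2\rfloor$ rows the law $\mu_\gamma$. Condition on $Z'F=0$;
the rows remain independent. Fix an invariant factor $q$ of $G$. The
kernel of the first $m-u$ rows in $(q^{-1}\Z/\Z)^m$ contains a subgroup
$K\cong(\Z/q)^u$. The next row divides the size of the kernel by at
least $q/\prod p$, where the product is over the prime powers
$p^e\mid q$ for which that row annihilates $K[p^e]$. For a row with law
$\mu_\gamma$, each of these events has probability at most
$|G|e^{-cm}$. For the other rows, we use~\eqref{eq:odl}. Summing over
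the rows and the invariant factors gives
\begin{align*}
 \E\bigl[\log\#\{F':Z'F'=0\}\bigm|Z'F=0\bigr]
 &\le\sum_{p,e}r_{p,e}\log p
 \Bigl(C(1+d)+\frac1e\sum_{f\le e}r_{p,f}\Bigr)\\
 &\le C(1+d)\log|\End G|,
\end{align*}
by Hardy's inequality. Thus, if $d^*(\Gamma_F)\le2t$, the kernel of
$Z'$ in $G^m$ has size at most $e^{C(1+t)\delta m}$ with conditional
probability at least $1/2$. Counting pairs $(F,Z')$, we obtain
\[
 \sum_{d^*(\Gamma_F)\le2t}\Prob[Z'F=0]\le2e^{C(1+t)\delta m}.
\]
On the other hand,
$\Prob[Z'F=0]=e^{d^*\lfloor m/2\rfloor}\Prob[ZF=0]$. Summing over
dyadic ranges of $d^*$ proves~\eqref{eq:i1}.

For~\eqref{eq:i2}, it remains to consider $F$ with $d^*<t_0$. If $F$
generates $H\le G$, then $\Prob[ZF=0]\le(1.1/|H|)^m$ by
Lemma~\ref{lem:short}(a). By Hoeffding's inequality for each nontrivial
character of $H$, at most $|H|^{m+1}e^{-0.32m}$ such $F$ are
structured. Sum over $H$. Finally, if $F$ is not structured, then
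$W_{1/4}(\Gamma_F)\le1+|G|e^{-m/40}$. This gives~\eqref{eq:i3}.
\end{proof}

\subsection{Symmetric matrices}

For the rest of this section, $B$ is a random binary $n\times n$
matrix. For $w\in\T^n$, let $\pi(w)$ be the probability that $w$ is
annihilated by a symmetric matrix with independent $\mu_{1/4}$ entries
on and above the diagonal. For torsion $w$, we have
$\Prob[Bw=y]\le\pi(w)$ for every $y$.

\begin{proposition}[Cokernel moments]\label{prop:mom}
There is an absolute $\eps_0>0$ such that the following holds.
\begin{enumerate}
\item[(a)] If $|\End G|\le e^{\eps_0n}$ and $X$ is a fixed symmetric
integer matrix, then $G$ is a quotient of $G_{B+X}$ with probability at
most
\[
 \frac{2|{\wedge^2}G|}{|\Aut G|}\le2\tau(G)\prod p^{-r(r+1)/2}.
\]
\item[(b)] Let $2\le q\le e^{\eps_0n}$. The sum of $\pi(w)$ over
$w\in(q^{-1}\Z/\Z)^n$ is at most $q^6$. The terms with
$0<|w|^2\le n/50$ contribute at most $e^{-cn}$. The terms with
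$|w|\le1$ and at least $\sqrt n$ nonzero coordinates contribute at most
$e^{-10n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $I,J\subseteq[n]$ be disjoint sets of size $m=\lfloor n/2\rfloor$.
As in~\cite[Section~4.3]{LYY}, we keep only the factors indexed by
$I\times J$ in the Fourier expansion. This gives
\begin{equation}\label{eq:block}
 \pi(w)\le\Prob[Zw_J=0,\ Z^Tw_I=0].
\end{equation}
The kernels of $Z$ and $Z^T$ in $G^m$ have the same size. Hence, for
$G=\Z/q$ and $\mathcal A\subseteq G^m$,
\[
 \sum_{w_J\in\mathcal A}\pi(w)\le
 q\sum_{F\in\mathcal A\times G^m}\Prob[ZF=0].
\]
Apply Lemma~\ref{lem:iid} to $G^2$, for three choices of $(I,J)$ whose
sets $J$ cover $[n]$. The three claims of (b) follow
from~\eqref{eq:i3}, from~\eqref{eq:i2}, and from~\eqref{eq:i1} with
Lemma~\ref{lem:short}(b), respectively.

For (a), it suffices to show that the expected number of generating
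$F\in G^n$ with $(B+X)F=0$ is at most $2|{\wedge^2}G|$. Write
$y_i=(F_i,\chi_i)\in G\oplus\widehat G$ and
$[y_i,y_j]=\chi_i(F_j)+\chi_j(F_i)$. By Fourier inversion, the
expectation is at most the sum of
\[
 |G|^{-n}\prod_{i<j}e^{-\frac14\sin^2\pi[y_i,y_j]}
 \prod_i|\cos\pi\chi_i(F_i)|
\]
over all $y$ with $F$ generating.

If we keep only the factors in $I\times J$ and sum over all $y$, we
obtain $|G|^{n-2m}$ times the left side of~\eqref{eq:i3} for $G^2$. The
terms with $[y_i,y_j]=0$ throughout $I\times J$ give the same
expression for a uniform matrix modulo $|G|$, which is
$|G|^{n-2m}\sum_F|\Gamma_F|^{-m}$. The other terms therefore contribute
at most $e^{-cn}$. By varying $I$ and $J$, we may restrict to $y$ with
$[y_i,y_j]=0$ for all $i\ne j$.

Split $[n]$ into three nearly equal parts, and let $H_1,H_2,H_3$ be the
subgroups generated by the corresponding $y_i$. They are pairwise
orthogonal, so $|H_i||H_j|\le|G|^2$. If one of these inequalities is
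strict, the triple contributes at most $|G|^62^{-n/6}$. There are at
most $|\End G|^{12}$ triples. Otherwise the three groups equal one
group $H=H^\perp$. As $H$ projects onto $G$, it is the graph of a
skew-symmetric map $\phi:G\to\widehat G$. Each of the $|{\wedge^2}G|$
alternating maps contributes at most $1$. For any other $\phi$, the
map $g\mapsto\phi(g)(g)$ is a homomorphism onto $\{0,1/2\}$, and the
diagonal factors limit the contribution to $2^{-n}$.
\end{proof}

\begin{corollary}[Bilinear equidistribution]\label{cor:bil}
There is an absolute $c_1>0$ for which the following is typical. For
every prime $q\le e^{c_1n}$ not dividing $\det(B)$, all
$X,X'\subseteq\{0,1\}^n$, and every residue $y$,
\[
 \#\{(x,x')\in X\times X':x^TB^{-1}x'\equiv y\pmod{q^2}\}
 \le q^{-2}|X||X'|+e^{-c_1n}4^n.
\]
\end{corollary}

\begin{proof}
Let $t\not\equiv0\pmod{q^2}$. By two applications of Cauchy--Schwarz,
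the exponential sum over $X\times X'$ at frequency $t$ is at most
$4^n(\E_ze^{-|w|^2})^{1/4}$ in absolute value. Here $z$ is the
difference of two independent uniform vectors in $\{0,1\}^n$, and
$w\in(q^{-2}\Z/\Z)^n$ solves $Bw=tz/q^2$. By
Proposition~\ref{prop:mom}(b),
\[
 \E_B\bigl[\mathbf1_{\{q\nmid\det(B)\}}\E_ze^{-|w|^2}\bigr]
 \le2^{-n}+e^{-n/50}+e^{-cn}.
\]
Markov's inequality and a union bound over $q,t$ finish the proof.
\end{proof}

\subsection{Characters of large order}

We need a variant of the bound of Jain, Sah, and Sawhney~\cite{JSS} on
the number of subset sums.

\begin{lemma}[Subset sums]\label{lem:sums}
Let $\Gamma\le\T^n$ be finite and $0<\lambda\le1$. If
$\rho_{1/2}(\Gamma)\ge e^{-\lambda n}$, then $\{0,1\}^n$ meets at most
$e^{C\sqrt\lambda n}$ cosets of $\Gamma^\perp$.
\end{lemma}

\begin{proof}
Let $s=\lambda^{-1/2}$, and let $Y\in\Z^n$ have law proportional to
$e^{-\pi\|y\|_2^2/s}$. Pairing $y$ with $-y$ shows that
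$\Prob[Y\in x+\Gamma^\perp]\ge e^{-\pi n/s}\Prob[Y\in\Gamma^\perp]$ for
$x\in\{0,1\}^n$. By Poisson summation and the same pairing, the
characteristic function of $Y$ is at least $e^{-s|\xi|^2}$. Jensen's
inequality gives
$\Prob[Y\in\Gamma^\perp]\ge\rho_s(\Gamma)\ge e^{-2s\lambda n}$.
\end{proof}

\begin{proposition}[Anticoncentration of characters]\label{prop:thin}
For every $0<\eps\le\eps_0/2$ there is $\lambda>0$ such that the
following holds with probability $1-O(e^{-n^{3/2}})$. Suppose that $B$
is invertible and $w$ is a character of $G_B$ of order
$q\ge e^{\eps n}$. Suppose also that either $q\le e^{2\eps n}$, or $q$
is prime and the hyperplane $w^\perp\le\F_q^n$ is spanned by vectors in
$\{0,1\}^n$. Then $\rho(w)<e^{-\lambda n}$.
\end{proposition}

\begin{proof}
Call $w$ \emph{bad} if it violates the statement for some invertible
binary matrix $B_0$. Fix a bad $w$. Let $\Gamma\le\T^{n(n+1)/2}$ be the
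annihilator of the lattice of symmetric integer matrices $X$ with
$Xw=0$. Then $|\Gamma|=q^n$. By Lemma~\ref{lem:sums}, $Bw$ takes at
most $e^{C\sqrt\lambda n^2}$ values. Hence
$W_{1/2}(\Gamma)\ge q^ne^{-C\sqrt\lambda n^2}\ge e^{\eps n^2/2}$ for
small $\lambda$. The lattice contains the matrices $xy^T+yx^T$, where
$x,y$ are columns of $B_0$, and these have full rank.
Lemma~\ref{lem:dilate}(b) gives
$d_{1/2}(\Gamma)\ge c\eps n^2/\log n$. Therefore
\[
 \Prob[Bw=0]\le\rho_{1/2}(\Gamma)\le e^{-c\eps n^2/\log n}\pi(w).
\]
Since $q\le n^n$, it is enough to show that $\sum\pi(w)\le n^{O(n)}$,
where the sum is over the bad $w$ of a given order $q$. For
$q\le e^{2\eps n}$ this follows from Proposition~\ref{prop:mom}(b).
Let $q$ be prime.

We first claim that a subspace $V\le\F_q^n$ of codimension $k$ lies in
at most $e^{C\sqrt\lambda nk}$ bad hyperplanes. Let $N(V)$ be their
number, and suppose that $k\ge2$. If $V$ has mass less than
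$e^{-\lambda n}/2$ under $\mu_{1/2}^{\otimes n}$, then every bad
hyperplane has mass at least $e^{-\lambda n}/2$ outside $V$. Averaging
gives $N(V)\le2e^{\lambda n}\max_{x\notin V}N(V+\langle x\rangle)$.
Otherwise $\{0,1\}^n$ meets at most $e^{C\sqrt\lambda n}$ cosets of $V$,
and every bad hyperplane through $V$ contains one of the nonzero ones.
The claim follows by induction.

Let $h$ be the corank of $Z$ modulo $q$. By the claim
and~\eqref{eq:block},
\[
 \sum_{w\text{ bad}}\pi(w)\le q\,\E e^{C\sqrt\lambda n(2h+1)}.
\]
It remains to prove that $\Prob[h=k]\le2^{m+2}e^{-cmk}$, with $c$
independent of $\lambda$. We follow~\cite{HKSS}. For $V\le\F_q^m$ of
codimension $k\ge1$, let $a(V)$ and $a'(V)$ be its masses under
$\mu_{1/4}^{\otimes m}$ and $\mu_{1/8}^{\otimes m}$. Fix a small
$\eps'\le\eps$. Choosing a basis among the rows shows that the row space
of $Z$ is such a $V$ with $a(V)<e^{-\eps'm}$ with probability at most
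$2^me^{-\eps'mk}$.

For the other $V$, Odlyzko's bound gives $k\le m/4$, and
Lemma~\ref{lem:dilate}(a), with dilation by $q$, gives
$a'(V)\ge e^{ck}a(V)$. Let $t=\lfloor m/2\rfloor$, and let
$Y_1,\ldots,Y_t$ be independent with law $\mu_{1/8}^{\otimes m}$.
Conditional on lying in $V$, they are linearly independent with
probability at least $1/2$. Complete them to a basis with rows $Z_i$ of
$Z$. At least $t$ rows are unused, so
\[
 \tfrac12a'(V)^t\,\Prob[\text{the rows of $Z$ span }V]
 \le2^ma(V)^t\,
 \Prob[Y_1,\ldots,Y_t,Z_1,\ldots,Z_{m-k-t}\text{ span }V].
\]
The events on the right are disjoint. Summing over $V$ gives the bound.
\end{proof}

Let $\lambda(\eps)$ be the constant in Proposition~\ref{prop:thin}. We
call an invertible $B$ \emph{$\eps$-regular} if
\begin{enumerate}
\item[(R1)] $\sigma_j(B)\ge n^{-1}e^{-\eps n/j}$ for all $j\le c_0n$;
\item[(R2)] $\nu(G_B)\le e^{\eps n}$ and $\sub(G_B)\le e^{\eps n}$;
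\item[(R3)] $\rho(w)\le e^{-\lambda(\eps)n}$ for every character $w$ of
$G_B$ of order at least $e^{\eps n}$.
\end{enumerate}

\begin{corollary}[Regularity]\label{cor:reg}
For fixed $0<\eps\le\eps_0/5$, it is typical that $B$ is
$\eps$-regular.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:spec}(a) gives (R1), and shows that $B$ and all
$B^{(i)}$ are typically invertible.

We treat large primes as in~\cite{NW}. Suppose that a prime
$p\ge e^{\eps n}$ divides $s_2(B)$, and choose $i$ in the support of
the kernel modulo $p$. Then $p\mid\det(B^{(i)})$, and the deleted
column lies in the column space of $B^{(i)}$ modulo $p$. Given
$B^{(i)}$, there are at most $n$ such primes. Each column space extends,
by coordinate vectors, to a hyperplane covered by
Proposition~\ref{prop:thin}. So typically there is no such $p$. A
character of order at least $e^{\eps n}$ then has a multiple covered by
Proposition~\ref{prop:thin}, and (R3) follows.

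Suppose that $\nu(G_B)>e^{\eps n}$. Start from
$G_B/s_2G_B\in\mathcal G$. Repeatedly lower the last layer at some
prime by one, or delete it if its height is two. This produces a
quotient $G\in\mathcal G$ with $e^{\eps n}<\nu(G)\le e^{5\eps n}$. By
Proposition~\ref{prop:mom}(a) and~\eqref{eq:sum}, the probability of
this is at most
\[
 2e^{-\eps n/4}\sum_{G\in\mathcal G}\tau(G)\prod p^{r^2/4-r(r+1)/2}
 =O(e^{-\eps n/4}).
\]

Finally, let $K=1/\eps$. If the part of $s_1(B)$ made of primes
$p\le n^K$ exceeds $e^{\eps n}$, it has a divisor $q$ between
$e^{\eps n}$ and $n^Ke^{\eps n}$. By Proposition~\ref{prop:mom}(a) for
$\Z/q$, this has probability at most
\[
 2e^{-\eps n/(2K)}\prod_{p\le n^K}\bigl(1+Cp^{-1+1/(2K)}\bigr)
 \le e^{-cn}.
\]
So typically $\tau(s_1)\le e^{\eps n}2^{n/K}$. By~\eqref{eq:groups},
$\sub(G_B)\le\tau(s_1)^2\nu(G_B)^3\le e^{7\eps n}$. Applying this with
$\eps/7$ gives (R2).
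\end{proof}

\section{Singular extensions}\label{sec:ext}

\subsection{Sets with nearly integral products}

The following lemma is a version of the determinant comparison used
in~\cite{OAI}.

\begin{lemma}[Nearly isotropic sets]\label{lem:sets}
With probability $1-O(e^{-n^{3/2}})$, a random binary $n\times n$ matrix
$B$ is singular or has the following property for all $\delta\ge0$. Let
$S\subseteq\{0,1\}^n$ be nonempty, and suppose that the subgroup
$H\le G_B$ generated by $S-S$ satisfies
$[H:H\cap H^\perp]\le n^{\delta n}$. If either $\|B^{-1}x\|_2\le n^2$
on $S$, or (R1) holds with $\eps=\delta$, then
$\log_2|S|\le C\delta n+o(n)$.
\end{lemma}

\begin{proof}
Let $U'$ belong to the list in Lemma~\ref{lem:oai}(b). In an echelon
basis, the restriction of the form $B$ to $U'^\perp$ is a principal
submatrix of $B$ plus a matrix independent of it. By
Lemma~\ref{lem:rank}(c), we may assume that all these restrictions have
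corank at most $n/\ell$. We also assume the conclusion of
Lemma~\ref{lem:spec}(c).

Take $S_0$ from Lemma~\ref{lem:oai}(a). Let $L$ be the lattice generated
by $S_0-S_0$, let $U$ be its span, and let $r=\dim U$. Use the norm
$\|\Psi x\|_2$, where $\Psi x=(x,n^{-2}B^{-1}x)$ in the first case and
$\Psi x=x$ in the second. Then $L$ has covolume at most $e^{Cn\ell}$.
The radical of the form $B^{-1}$ on $U$ is $U\cap BU^\perp$. Its
dimension is the corank of $B$ on $U^\perp$, which is $o(n)$ by
Lemma~\ref{lem:oai}(b). So $B^{-1}$ has rank $r'=r-o(n)$ on $U$.

This form is integral on a sublattice of $L$ of index at most
$n^{\delta n}$. The quotient of that sublattice by its radical has a
nonzero integer Gram determinant, and the radical has covolume at least
one. Hence
\[
 1\le n^{2\delta n+o(n)}\Pi,
\]
where $\Pi$ is the product of the $r'$ largest singular values of the
form $B^{-1}$ in the chosen norm. All but $o(n)$ of them are at most
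$n^{-1/4}$. The others are at most $n^2$ in the first case, and have
product at most $n^{\delta n+o(n)}$ in the second. Thus
$r/4\le3\delta n+o(n)$.
\end{proof}

\begin{lemma}[No additional vectors]\label{lem:hidden}
There is an absolute $\eps_2>0$ for which the following is typical for
a random binary $n\times n$ matrix
$B=\left(\begin{smallmatrix}E&y\\y^T&*\end{smallmatrix}\right)$. The
block $E$ is invertible, and every $u\in\Q^{n-1}$ with
\[
 Eu\in\{0,1\}^{n-2}\times\{a\in\Z:|a|\le e^{\eps_2n}\},\qquad
 u^TEu\in\Z,\qquad u^Ty\in\Z
\]
has at most one nonzero coordinate.
\end{lemma}

\begin{proof}
Let $\eps'=\eps_0/10$, and take $\eps_2$ much smaller than $\eps'$ and
$\lambda(\eps')$. We may assume that $E$ is both $\eps'$-regular and
$\eps_2$-regular. Put $x=Eu$, and let $k$ be the least common
denominator of $u$.

Suppose that $k\ge e^{\eps'n}$. The class of $x$ lies in one of at most
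$e^{\eps_2n}$ isotropic subgroups of $G_E$. Fix this subgroup and the
last coordinate of $x$, and apply Lemma~\ref{lem:sets}. This shows that
$E$ determines at most $e^{C\eps_2n}$ candidates $u$. By (R3), each
satisfies $u^Ty\in\Z$ with probability $O(e^{-\lambda(\eps')n})$.

Suppose next that $k<e^{\eps'n}$ and that $u$ has at least $\sqrt n$
nonzero coordinates. By (R1), $\|ku\|_2\le e^{2\eps'n}$. Let
$q=\lceil e^{3\eps'n}\rceil$ and $w=ku/q$. Then $|w|\le1$, and
$Ew=kx/q$ has at most $4^n$ possible values.
Proposition~\ref{prop:mom}(b) bounds the probability by
$O(4^ne^{-10n})$.

Finally, suppose that the support of $u$ has size $2\le s<\sqrt n$.
Choose the support, $s$ rows that are independent on it, and the
corresponding coordinates of $x$. There are $e^{\eps_2n+o(n)}$ choices,
and exposing these rows determines $u$. On the support, at least
$n-2s-2$ other rows are independent and must have inner product $0$ or
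$1$ with $u$. Each does so with probability at most $3/4$.
\end{proof}

\subsection{Generic indices}

Let $A$ be a binary $n\times n$ matrix of corank one, with primitive
integer kernel vector $v$. Its adjugate is $\pm c_Avv^T$ for a positive
integer $c_A\le n^n$, so
\begin{equation}\label{eq:adj}
 |\det(A^{(i)})|=c_Av_i^2.
\end{equation}
Put $\eps_*=\eps_0/10$ and $\ell=\log\log n$. We call the index $i$
\emph{generic} if $|v_i|\ge\|v\|_2/n$ and
\begin{equation}\label{eq:generic}
 \gcd(v_i,c_A)\text{ is at most $n^{n/\ell}$ and has no prime factor
 above $e^{\eps_*n}$.}
\end{equation}

\begin{lemma}[Most indices are generic]\label{lem:generic}
Outside an event of probability $O(4^{-n})$, if $A$ has corank one,
then~\eqref{eq:generic} holds for all but $o(n)$ of the indices with
$v_i\ne0$.
\end{lemma}

\begin{proof}
Suppose that $q$ divides $k+1$ nonzero coordinates of $v$. Deleting one
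of these indices leaves an invertible matrix $B$. The remaining
coordinates of $v/q$ form a character $w$ of $G_B$ of order $q$, which
vanishes on a set $I$ of size $k$. We exclude this in two ranges.

First let $e^{\eps_*n}\le q\le e^{2\eps_*n}$, and let $k$ be a large
constant. By Proposition~\ref{prop:thin}, applied with $\eps_*$ and
$3\eps_*/2$, we may assume that $\rho(w)\le e^{-cn}$. The rows in $I$
are independent outside $I$, so
$\Prob[Bw=0]\le e^{-cnk}\Prob[B^{(I)}w_{I^c}=0]$. By
Proposition~\ref{prop:mom}(b), the sum over $w$, $q$, and the indices
is $O(4^{-n})$.

Next let $q>e^{\eps_*n}$ be prime, and let $k=\lceil n^{0.9}\rceil$.
Since $B$ is invertible, Lemma~\ref{lem:dilate}(b) gives
$\log(q\rho(w))\le C\log(1/\rho(w))\log n$. Hence
$\rho(w)\le e^{-cn/\log n}$. By Lemma~\ref{lem:rank}(c), we may assume
that $B^{(I)}$ has corank at most $n^{0.6}$ modulo $q$, for all $I$ and
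all primes $q\le n^n$. Then $B^{(I)}$ and at most $n^{0.6}$ rows of
$B_{I\times I^c}$ span all rows of $B_{I\times I^c}$ modulo $q$. This
span lies in $w^\perp$. Given $q$, $I$, and the chosen rows, the
probability is at most $e^{-cn^{1.9}/\log n}$. This survives the union
bound.

The second range shows that the $O(\log n)$ prime factors of $c_A$
above $e^{\eps_*n}$ affect $o(n)$ indices. Suppose that $\sqrt n$ other
indices violate~\eqref{eq:generic}. Give each prime power
$p^e\mid c_A$ the weight $\log p$. The total weight is at most
$n\log n$, and each of these $v_i$ is divisible by prime powers of
total weight at least $n\log n/\ell$. By Jensen's inequality, for
constant $k$, some $k+1$ of them share weight at least
$\frac12\ell^{-k-1}n\log n>n$. Their common divisor has a factor in the
first range, which has been excluded.
\end{proof}

For a binary matrix $B$ of size $n-1$, let $M(B)$ count the binary
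matrices $A$ of corank one such that $A^{(n)}=B$ and $n$ is generic.

\begin{proposition}[Moment of the number of extensions]\label{prop:ext}
We have $\E M(B)^{4/3}\le2^{o(n)}$. Consequently, for every set
$\mathcal B$ of binary matrices of size $n-1$,
\begin{equation}\label{eq:transfer}
 \Prob[\corank(A)=1,\ A^{(i)}\in\mathcal B\text{ for some generic }i]
 \le2^{-n+o(n)}\Prob[B\in\mathcal B]^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
Since $M(B)\le2^n$, we may discard events of probability $O(e^{-2n})$.
Thus we assume that $B$ is invertible and satisfies
Lemma~\ref{lem:sets}. By Proposition~\ref{prop:mom}(b), we may also
assume that $|G_B[q]|\le e^{3n}$ for all $q\le e^{2\eps_*n}$.

An extension $A$ is determined by its new column
$x\in\{0,1\}^{n-1}$, and $\|B^{-1}x\|_2\le n$. In $G_B$, the element
$x$ has order $|v_n|$ and satisfies $b(x,x)=0$. By~\eqref{eq:adj},
$x^\perp/\langle x\rangle$ has order $c_A$. As $G_B/x^\perp$ is cyclic,
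$c_AG_B$ has two generators. Hence $s_3(B)\mid c_A$.

Classify the extensions by $g=\gcd(v_n,c_A)$ and by a subgroup $P$ from
Lemma~\ref{lem:iso} containing $x$. The number $g$ is a divisor of
$\det(B)$ of size at most $n^{n/\ell}$. There are $2^{o(n)}$ such
divisors. Indeed, the primes below $\sqrt n$ allow $2^{o(n)}$ choices,
and we select at most $2n/\ell$ of the at most $2n$ other prime
factors.

For $x,y$ in one class, we claim that $g\,b(x,y)=0$. Fix a prime $p$,
and consider the extension given by $x$. If $g$ and $v_n$ have the same
valuation at $p$, then $gx=0$ in the $p$-part of $G_B$. Otherwise $g$
and $c_A$ have the same valuation, and we use $s_3b(x,y)=0$.

The subgroup $H$ generated by the differences in a class therefore has
$[H:H\cap H^\perp]\le|G_B[g]|$. By~\eqref{eq:generic}, $g$ is a product
of $o(\log n)$ integers, each at most $e^{2\eps_*n}$. Hence
$|G_B[g]|\le n^{o(n)}$. By Lemma~\ref{lem:sets}, each class has
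$2^{o(n)}$ elements, so
\[
 M(B)\le2^{o(n)}\tau(s_2(B)).
\]
Separating the primes below $n^{0.99}$ gives
$\log_2\tau(s)\le1.02\log_ns+o(n)$ for $s\le n^n$. Since
$\frac43\cdot1.02<\frac75$, Lemma~\ref{lem:oai}(c) proves the moment
bound. The probability in~\eqref{eq:transfer} is at most
$n2^{-n}\E[M(B)\mathbf1_{\{B\in\mathcal B\}}]$, and H\"older's
inequality applies.
\end{proof}

\section{The exchange and completion of the proof}\label{sec:exchange}

\begin{proposition}[Delocalized corank one]\label{prop:main}
Fix $0<\kappa<1/2$. A random binary $n\times n$ matrix is delocalized
and has corank one with probability $O(n^{3/2+3\kappa}2^{-n})$.
\end{proposition}

Choose a small absolute constant $\eps_1>0$, and then a much smaller
$\eps>0$. For a binary matrix $B$ of size $n-1$, let $E$ and $D$ be its
leading principal submatrices of sizes $n-2$ and $n-3$. Let
$\mathcal B$ be the set of $B$ for which one of the following fails in
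some ordering of the indices:
\begin{itemize}
\item $D$ and $E$ are $\eps$-regular, and $E$ is also
$(\eps_1/5)$-regular;
\item $D$ satisfies Corollary~\ref{cor:bil}, and $B$ satisfies
Lemma~\ref{lem:hidden};
\item $M(B)\le e^{\eps n}$.
\end{itemize}
Then $\Prob[B\in\mathcal B]\le e^{-cn}$.

Let $D$ be $\eps$-regular. Call $D$ \emph{tame} if it satisfies
Lemma~\ref{lem:spec}(b) and $\sigma_{20}(D)\ge n^{-10}$. Put
$R=2n^{1/2+\kappa}$ if $D$ is tame, and $R=n^2+n/\sigma_{20}(D)$
otherwise. Put $R=0$ if $D$ is not $\eps$-regular. By
Lemma~\ref{lem:spec}(a),(b) and (R1),
\begin{equation}\label{eq:R}
 (\E R^{10})^{1/10}\le Cn^{1/2+\kappa}.
\end{equation}

\subsection{Choosing three indices}

If $A$ has corank one, it defines a nondegenerate bilinear form
$\langle\cdot,\cdot\rangle$ on $\Q^n/\ker A$. Suppose that its leading
block $D$ of size $n-3$ is invertible. Let $\bar z$ be the projection
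of $z$ to the plane orthogonal to $e_1,\ldots,e_{n-3}$, and put
\[
 f(z)=\langle\bar z,\bar z\rangle,\qquad
 \alpha(z,z')^2=
 \frac{|f(z)f(z')-\langle\bar z,\bar z'\rangle^2|}{|f(z)f(z')|}.
\]
Call $A$ \emph{good} if it has corank one, each of its last three
indices $i$ is generic with $A^{(i)}\notin\mathcal B$, and the
following holds. For some power of two $\Phi$ and all
$z,z'\in\{e_{n-2},e_{n-1},e_n\}$,
\begin{equation}\label{eq:shape}
 \frac{\Phi}{C_0n}\le|f(z)|\le\Phi,\qquad
 \alpha(z,z')\le\alpha_0:=C_0\min\{\sqrt{R/\Phi},\,n\}.
\end{equation}
Here $C_0$ is a large absolute constant.

\begin{lemma}[Choice of indices]\label{lem:indices}
The probability in Proposition~\ref{prop:main} is at most
$C\,\Prob[A\text{ is good}]+2^{-n}e^{-cn}$.
\end{lemma}

\begin{proof}
Let $A$ be delocalized of corank one. We may assume the conclusion of
Lemma~\ref{lem:generic} and, by~\eqref{eq:transfer}, that
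$A^{(i)}\notin\mathcal B$ for all generic $i$. By symmetry, it suffices
to find $cn^3$ triples of generic indices satisfying~\eqref{eq:shape}.

Normalize the kernel vector by $\|v\|_2^2=n$. Let $A^+$ be the
pseudoinverse, and put $h=\|A^+\|_{\mathrm{HS}}/n$. The function
\[
 \Theta(i,i',j,j')=(v_{i'}e_i-v_ie_{i'})^TA^+(v_{j'}e_j-v_je_{j'})
\]
has mean square $4h^2$. As a function of any one argument, it is a
vector to which~\eqref{eq:deloc} applies. Summing the square
of~\eqref{eq:deloc} over the other free arguments shows that fixing one
argument reduces the mean square by at most a factor $\delta_0^2$,
except for $10^{-12}n$ values. Fixing all four in turn gives
$|\Theta|\ge2\delta_0^4h$ outside $4\cdot10^{-12}n^4$ quadruples.

There is a set $I$ of at least $0.4n$ generic indices with
$\delta_0\le|v_i|\le10$, on which $A^+_{ii}$ does not change sign. For
$i,j\in I$, put $g_{ij}=A^+_{ij}/(v_iv_j)$ and
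$d_{ij}=g_{ii}+g_{jj}-2g_{ij}$. Then
\[
 \Theta=-\tfrac12v_iv_{i'}v_jv_{j'}(d_{ij}-d_{ij'}-d_{i'j}+d_{i'j'}).
\]
For small $c$, at most one percent of the pairs in $I^2$ have
$|d_{ij}|\le ch$. Otherwise Cauchy--Schwarz would give $10^{-8}|I|^4$
quadruples with $|\Theta|<2\delta_0^4h$. By Markov's inequality, at most
one percent have $|g_{ij}|>Ch$. So, for most triples $\{i,j,k\}$ in
$I$, all three pairs satisfy
\[
 |d_{ij}|\asymp|g_{ii}|+|g_{jj}|+h\le Cnh.
\]
In particular, the largest of the three values is at most a constant
times the sum of any two.

Move such a triple to the end. The vector $y=e_i-(v_i/v_j)e_j$ is
orthogonal to $v$, and solving $Au=y$ with $u_j=0$ gives
\[
 \frac{\det(A^{(\{i,j\})})}{\det(A^{(j)})}=y^TA^+y=v_i^2d_{ij}.
\]
By~\eqref{eq:adj}, the Gram determinants of the three pairs among
$\bar e_i,\bar e_j,\bar e_k$ have absolute values comparable to one
number $\Delta$. Since $f(e_k)=\det(A^{(\{i,j\})})/\det(D)$, we get
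$|f(e_k)|\asymp\Delta|d_{ij}|$. Let $\Phi$ be the least power of two
above the three values of $|f|$. The first part of~\eqref{eq:shape}
follows, and so does $\Phi\alpha^2\le C/h$. By interlacing,
$1/h\le n\sigma_{20}(D)\le R$. Finally,
$v_i\bar e_i+v_j\bar e_j+v_k\bar e_k=0$ gives $\Delta\le C\Phi^2$, and
hence $\alpha\le Cn$.
\end{proof}

\subsection{Lattices and cells}

Fix $D$. For each good $A$ with leading block $D$, choose a maximal
integral lattice $\Lambda$ containing the image of $\Z^n$ in
$\Q^n/\ker A$. Mark the vectors $e_1,\ldots,e_{n-3}$, and fix one
representative of each isometry class of marked lattices. Then $A$ is
recorded by an ordered triple of vectors in a representative, and the
triple determines $A$.

On the real plane orthogonal to the marked vectors, the form is
$\pm(x_1^2+x_2^2)$ or $x_1x_2$. In the first case, let
$\theta\in\R/\pi\Z$ be the polar angle, so that
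$\alpha(z,z')=|\sin(\theta-\theta')|$. In the second, let
$\theta=\frac12\log|x_1/x_2|$. Then $\alpha(z,z')$ equals
$|\sinh(\theta-\theta')|$ if $f(z)f(z')>0$, and $\cosh(\theta-\theta')$
otherwise.

The automorphisms of the marked lattice act faithfully on its
projection $\bar\Lambda$, a lattice of rank two. They form either a
group of bounded order, or a group with an infinite cyclic subgroup of
bounded index. In the latter case, the generator translates $\theta$ by
some $\omega\ge\log2$, since its trace is an integer. We then choose
each triple so that its first vector has $\theta\in[0,\omega)$.

We now sort the triples into \emph{cells}. Given $\Lambda$ and $\Phi$,
put $\alpha_1=\min\{\alpha_0,1\}$. In the indefinite case, use the
intervals of length $\operatorname{arsinh}\alpha_0+\alpha_1$ that start
at multiples of $\alpha_1$. In the definite case, use the arcs of
length $5\alpha_1$ that start at multiples of $\alpha_1$ in $[0,\pi)$.
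By~\eqref{eq:shape}, one of these contains the three values of
$\theta$. A cell consists of the triples with the same $\Lambda$,
$\Phi$, and chosen interval. If $\alpha_0<1$, then $f$ has constant
sign on each triple, and we separate the two signs as well. The
\emph{points} of a cell are the vectors occurring in its triples.

Any two points of a cell satisfy $\alpha(z,z')\le C\alpha_0$. In each
of the three cases for $\alpha$, we therefore have
\begin{equation}\label{eq:window}
 \Bigl||\langle\bar z,\bar z'\rangle|-\sqrt{|f(z)f(z')|}\Bigr|
 \le\Phi\,\alpha(z,z')^2\le CR.
\end{equation}

The \emph{label} of a point $z$ consists of the bit
$\langle z,z\rangle$ and the vector
$x_z=(\langle z,e_i\rangle)_{i\le n-3}$. There are $2^{n-2}$ labels. The
label determines the Gram matrix $E_z$ of $e_1,\ldots,e_{n-3},z$, and
hence $f(z)$. For two points, let $B'$ be the Gram matrix of
$e_1,\ldots,e_{n-3},z,z'$. It is determined by the two labels and the
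integer
\begin{equation}\label{eq:a}
 a=\langle z,z'\rangle=x_z^TD^{-1}x_{z'}+\langle\bar z,\bar z'\rangle.
\end{equation}
By (R1), points of a common cell have $|f(z)|,|a|\le e^{2\eps n}$.

\begin{lemma}[Pairs in a cell]\label{lem:pairs}
For each point $z$ of a cell, at most two points $z'$ of that cell have
$\bar z'$ proportional to $\bar z$. An invertible matrix $B'$ arises
from at most $C(\log n)^3T(B')$ choices of a cell and an ordered pair of
its points.
\end{lemma}

\begin{proof}
If $\bar z'$ is proportional to $\bar z$, let $u$ be the coordinate
vector of $z'$ with respect to $e_1,\ldots,e_{n-3},z$. Let $z''$ be
another member of a triple containing $z$. The Gram matrix of
$e_1,\ldots,e_{n-3},z,z''$ satisfies Lemma~\ref{lem:hidden}. Since
$\Lambda$ is integral, $u$ meets the conditions of that lemma. Thus
$z'$ is a multiple of $z$. Labels are binary and nonzero, so
$z'=\pm z$.

A pair with Gram matrix $B'$ identifies $\Lambda$ with one of the
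$T(B')$ maximal integral lattices for $B'$. That lattice determines the
representative $\Lambda$, and determines the pair up to automorphisms.
If the automorphism group is infinite, all points have $\theta$ within
$O(\log n)$ of $[0,\omega)$. So each orbit contains $O(\log n)$ pairs
of points. Finally, a point is compatible with $O(\log n)$ values of
$\Phi$, and lies in $O(\log n)$ intervals for each.
\end{proof}

\subsection{Counting close pairs}

Let $q$ be $1$ or an odd prime at most $2e^{\eps n}$. An ordered pair of
points of a cell is \emph{$q$-close} if $B'$ is invertible,
$q^2\mid\det(B')$, and $q$ is coprime to
$\det(D)\det(E_z)\det(E_{z'})$. Let $P_q(D)$ be the number of $q$-close
pairs, summed over all cells.

\begin{lemma}[Close pairs]\label{lem:close}
For a random binary matrix $D$ of size $n-3$,
\[
 \E P_q(D)\le Cn^{1/2+2\kappa}q^{-2}4^n.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pairs}, it suffices to bound $\sum T(B')$, where the
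sum is over the distinct matrices $B'$ arising from close pairs.

First consider those with $\nu(G_{B'})>e^{\eps_1n}$. The characters of
$G_{B'}$ with last coordinate zero form a subgroup with cyclic
quotient. They are characters of $G_{E_z}$ that annihilate
$(x_{z'},a)$. In particular, $s_{j+1}(B')\mid s_j(E_z)$. By (R2) for
$E_z$, together with~\eqref{eq:groups} and~\eqref{eq:T},
\[
 T(B')\le e^{4\eps n},\qquad s_2(B')\ge e^{\eps_1n/5}.
\]
So $(x_{z'},a)$ is annihilated by a character of $G_{E_z}$ of order at
least $e^{\eps_1n/5}$. Such characters generate at most $e^{\eps n}$
cyclic groups. By (R3) and a sum over $a$, these matrices contribute at
most $4^ne^{-\lambda(\eps_1/5)n+8\eps n}\le q^{-2}4^n$.

For the other matrices, fix $G=G_{B'}/s_2G_{B'}\in\mathcal G$, and let
$s$ be its exponent. By~\eqref{eq:sum}, there are $O(e^{\eps_1n})$
choices of $G$. By~\eqref{eq:groups} and~\eqref{eq:T},
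\[
 T(B')\le t(G):=10\tau(G)^3\prod_{r\ge3}p^{r^2/4}.
\]
For random $D$ and two independent uniform labels, let $\mathcal E_G$
be the event that $G$ is a quotient of $G_{B'}$ for some integer $a$.
Only $a$ modulo $s$ matters, so Proposition~\ref{prop:mom}(a) gives
\begin{equation}\label{eq:EG}
 \Prob[\mathcal E_G]\le2s\,\tau(G)\prod p^{-r(r+1)/2}.
\end{equation}

Fix $D$, and partition the labels according to the following data.
\begin{enumerate}
\item[(i)] The residue of $f(z)$ modulo $q^2$.
\item[(ii)] The class of $x_z$ in $G_D/sG_D$. Simultaneous row and
column operations reduce $x_z$ modulo $s$ to a fixed representative of
this class; we also record the resulting diagonal entry modulo $s$.
These data determine whether $\mathcal E_G$ holds.
\item[(iii)] To within $e^{-3\eps n}$, the number $\sqrt{|f(z)|}$ and the
inner products of $x_z$ with the $19$ unit eigenvectors of $D$ whose
eigenvalues are smallest in absolute value.
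\item[(iv)] If $D$ is tame, then to within $n^{-12}$ also the inner
products with the other eigenvectors whose eigenvalues are below
$(n-3)^{1/2-\kappa}$ in absolute value.
\end{enumerate}
By (R1) and (R2), there are $e^{O(\eps_1n)}$ classes.

Fix two classes $X,X'$. The data in (iii) and (iv) determine
$x_z^TD^{-1}x_{z'}$ up to $O(R)$, since the unrecorded eigenvectors
contribute at most $R$. By~\eqref{eq:window} and~\eqref{eq:a}, $a$ has
$O(R)$ possible values. For each of them, closeness requires
\[
 (a-x_z^TD^{-1}x_{z'})^2\equiv f(z)f(z')\pmod{q^2}.
\]
The right side is a fixed unit, so $x_z^TD^{-1}x_{z'}$ has at most two
possible residues. By Corollary~\ref{cor:bil}, the two classes give at
most $CR(q^{-2}|X||X'|+e^{-c_1n}4^n)$ matrices $B'$.

For small $\eps_1$, the error terms total $O(q^{-2}4^n)$, even with the
weights $t(G)$. After averaging over $D$, the main terms total at most
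\[
 Cq^{-2}4^n\sum_Gt(G)\,\E[R\mathbf1_{\mathcal E_G}]
 \le Cn^{1/2+\kappa}q^{-2}4^n\sum_Gt(G)\,\Prob[\mathcal E_G]^{9/10},
\]
by~\eqref{eq:R} and H\"older's inequality. By~\eqref{eq:EG}, each term
of the last sum is at most $C\tau(G)^4\prod p^{-\beta_r}$, where
$\beta_2=1.8$ and $\beta_r=0.9(r(r+1)/2-1)-r^2/4$ for $r\ge3$. The sum
converges by~\eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Consider a cell with $N$ points. The first two vectors of each triple
form a $1$-close pair. So the cells with $N\le n^{1+\kappa}$ contain at
most $n^{1+\kappa}P_1(D)$ triples in total.

Suppose that $N>n^{1+\kappa}$, and let $Q$ be the largest power of two
not exceeding $\min\{N/100,e^{\eps n}\}$. Since $M(A^{(n)})\le e^{\eps n}$
for good $A$, the cell contains at most $200N^2Q$ triples.

For a prime $q\in[Q,2Q]$, let $N_q$ count the points with
$q\nmid\det(D)\det(E_z)$. Each point fails this for at most $2n$ of the
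at least $n^{1+\kappa/2}$ primes. So the average of $N_q$ is at least
$0.9N$. Assign each of these points to a line containing $\bar z$ in
$\bar\Lambda/q\bar\Lambda\cong\F_q^2$. If $z,z'$ are assigned to the same
line and $\bar z,\bar z'$ are independent over $\R$, then
$e_1,\ldots,e_{n-3},z,z'$ generate a sublattice of $\Lambda$ of index
divisible by $q$. Since $\Lambda$ is integral, $q^2\mid\det(B')$.

By Cauchy--Schwarz and Lemma~\ref{lem:pairs}, the cell therefore has at
least $N_q^2/(q+1)-2N$ pairs that are $q$-close. The average of this
number over $q$ is at least $N^2/(4Q)$. Hence the number of good
matrices with leading block $D$ is at most
\[
 n^{1+\kappa}P_1(D)
 +800\sum_QQ^2\operatorname*{avg}_{q\in[Q,2Q]}P_q(D).
\]
There are at most $n$ values of $Q$. By Lemma~\ref{lem:close}, the
expectation is $O(n^{3/2+3\kappa}4^n)$. Each $D$ has $2^{3n-3}$ binary
extensions of size $n$, and Lemma~\ref{lem:indices} finishes the proof.
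\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A$ be a random binary $n\times n$ matrix. By
Propositions~\ref{prop:deloc} and~\ref{prop:main}, the probability that
$A$ has corank one and is not trivially singular is
$O_\eps(n^{3/2+\eps}2^{-n})$.

Suppose that $A$ is not trivially singular and has corank $k\ge2$. By
Lemma~\ref{lem:rank}(c), we may assume that $k\le n^{3/5}$. As
in~\cite[Section~2]{OAI}, choose $k-1$ coordinates that are independent
on $\ker A$, and flip the corresponding diagonal bits to obtain $A'$.
Pairing the equation $A'v=0$ with $\ker A$ shows that $v$ vanishes on
these coordinates. So $\ker A'$ is a line in $\ker A$, spanned by a
vector $v$ with some $v_j=0$. In particular, $A'$ is not trivially
singular. Each $A'$ arises from $2^{o(n)}$ matrices $A$.

By Proposition~\ref{prop:deloc} and Lemma~\ref{lem:generic}, we may
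assume that $A'$ is delocalized and has a generic index $i$. Place $j$
last in $A'^{(i)}$. This matrix violates Lemma~\ref{lem:hidden}, with
$u$ the restriction of $-v/v_i$ to $[n]\setminus\{i,j\}$.
By~\eqref{eq:transfer}, the case $k\ge2$ has probability at most
$2^{-n}e^{-cn}$.

The correspondence in the proof of Corollary~\ref{cor:binary} now gives
the first assertion. Each of the $n(n-1)$ events that two specified rows
of $S_n$ are equal, or are opposite, has probability $2^{-n}$. Any two
of them hold together with probability $O(4^{-n})$. Their union has
probability $n(n-1)2^{-n}+O(n^44^{-n})$, which gives the second
assertion.
\end{proof}

\end{document}
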